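\documentclass[reqno]{amsart}
\usepackage[left=3cm,right=3cm,bottom=3.5cm]{geometry}
\usepackage{amssymb,enumerate,hyperref}

\def\R{\mathbb{R}}
\def\L{\mathcal{L}}
\def\E{\mathcal{E}}
\def\J{\mathcal{J}}
\def\supp{{\rm supp}\,}
\def\sgn{{\rm sgn}}
\def\one{\mathbf{1}}
\renewcommand{\d}{\,\text{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}

\newtheorem{theorem}{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Non-vanishing beyond the one-level density]{Non-vanishing of Modular $L$-Functions of Prime Level \\ beyond the One-Level Density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F66, 11F67, 11G40, 11M26, 42A05}
\keywords{Families of $L$-functions; low-lying zeros; non-vanishing; analytic rank; Fourier optimization}

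\begin{document}

\begin{abstract}
Assuming the generalized Riemann hypothesis, Iwaniec, Luo, and Sarnak (2000) proved that $L(\frac12,f)\neq0$ for at least $56.77\%$ of the even newforms of fixed weight and large prime level $N$, and that the analytic rank of $J_0(N)$ is less than $0.99$ times its dimension. Their test functions are optimal for the known range of the one-level density. Under the same hypothesis, and without averaging over the level, we improve these constants to $57.5\%$ and $0.98$. We allow the test function to depend on the newform, and this leads to an extremal problem for a two-parameter family of entire functions of exponential type.
\end{abstract}

\maketitle

\section{Introduction}
We study how often a modular $L$-function of large prime level can vanish at the central point. Our main result, Theorem \ref{Main}, shows that the optimal bounds coming from the one-level density can be beaten without enlarging its Fourier support. It follows from Theorem \ref{Reduction}, which converts the question into an extremal problem, and Theorem \ref{Numerics}, which estimates the solution of that problem. The arithmetic input is Theorem \ref{Moments}.

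\subsection{Vanishing at the central point}
Fix an even integer $k\geq2$. For a prime $N$, let $H(N)$ be the set of newforms of weight $k$ on $\Gamma_0(N)$. Each $f\in H(N)$ has an $L$-function
\[
L(s,f)=\sum_{n=1}^\infty\lambda_f(n)n^{-s},\qquad |\lambda_f(n)|\leq d(n),
\]
with root number $\eps_f=\pm1$. For a sign $\eta$, let $H^\eta(N)$ consist of the forms with $\eps_f=\eta$. Asymptotically, each sign accounts for half of the family. We write $r_f$ for the order of vanishing of $L(s,f)$ at $s=\frac12$ and set
\[
\mathcal R_\eta:=\limsup_{N\to\infty}\frac1{|H^\eta(N)|}\sum_{f\in H^\eta(N)}r_f.
\]
All limits in $N$ are taken over the primes. It is conjectured that $\mathcal R_+=0$ and $\mathcal R_-=1$; see \cite{Br,ILS}. When $k=2$, the sum of all the $r_f$ is the analytic rank of the Jacobian $J_0(N)$, whose dimension is $|H(N)|$.

By GRH we mean the Riemann hypothesis for $\zeta(s)$, for Dirichlet $L$-functions, and for $L(s,f)$ and $L(s,{\rm sym}^2f)$. We assume it throughout. Write the non-trivial zeros of $L(s,f)$ as $\frac12+i\gamma_f$, put $\L=\log N$ and $\wh\phi(\xi)=\int_\R\phi(x)e^{-2\pi ix\xi}\d x$, and define
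\[
D(f;\phi):=\sum_{\gamma_f}\phi\left(\frac{\gamma_f\L}{2\pi}\right),
\]
counting multiplicities. Iwaniec, Luo, and Sarnak \cite{ILS} proved that, for even Schwartz functions $\phi$ with $\supp\wh\phi\subset(-2,2)$, the average of $D(f;\phi)$ over $H^\eta(N)$ tends to
\begin{equation}\label{Density}
\int_\R\phi(x)W_\eta(x)\d x=\wh\phi(0)+\frac{\phi(0)}2-\eta\int_1^\infty\wh\phi(\xi)\d\xi,
\end{equation}
where
\[
W_+(x)=1+\frac{\sin2\pi x}{2\pi x}\qquad\text{and}\qquad W_-(x)=1-\frac{\sin2\pi x}{2\pi x}+\delta_0(x).
\]
If $\phi\geq0$ and $\phi(0)=1$, then $r_f\leq D(f;\phi)$. By finding the best such $\phi$, they obtained the following.

\begin{theoremA}[cf. {\cite[Section 1 and Appendix A]{ILS}}]
Assume GRH. Then
\[
\mathcal R_+\leq\frac{3+\cot\frac14}8=0.8645\ldots\qquad\text{and}\qquad\mathcal R_-\leq\frac{5+\cot\frac14}8=1.1145\ldots.
\]
\end{theoremA}

Since $(-1)^{r_f}=\eps_f$, this gives $L(\frac12,f)\neq0$ for at least $56.77\%$ of the even forms and $L'(\frac12,f)\neq0$ for at least $94.27\%$ of the odd forms. These proportions are usually quoted as $9/16$ and $15/16$. For comparison, the mollifier method of Iwaniec and Sarnak \cite{IS} gives one half of the even forms unconditionally.

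No other choice of $\phi$ improves Theorem A; see also Carneiro, Chirre, and Milinovich \cite{CChiM}, who solve this optimization problem with reproducing kernels. Larger supports, and hence better proportions, are available after an additional average over the level, by work of Baluyot, Chandee, and Li \cite{BCL} and of Chandee, Li, and Milinovich \cite{CLM}. For an individual level, the higher moments of $D(f;\phi)$ were computed by Hughes and Miller \cite{HM} and by Cohen et al.\ \cite{Coh}. They improve the bounds for the proportion of forms that vanish to high order \cite{Coh,LM} but, as far as we know, they have not led to better constants in Theorem A. This leaves the problem of whether GRH alone yields more than Theorem A at every large prime level. We show that it does.

\begin{theorem}\label{Main}
Assume GRH and fix an even $k\geq2$. Then
\[
\mathcal R_+<0.8496\qquad\text{and}\qquad\mathcal R_-<1.109.
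\]
In particular, for every sufficiently large prime $N$:
\begin{enumerate}[(i)]
\item $L(\frac12,f)\neq0$ for more than $57.5\%$ of the forms $f\in H^+(N)$;
\item $L'(\frac12,f)\neq0$ for more than $94.55\%$ of the forms $f\in H^-(N)$;
\item the analytic rank of $J_0(N)$ is less than $0.98\dim J_0(N)$.
\end{enumerate}
\end{theorem}

\subsection{An extremal problem for families of entire functions}
The inequality $r_f\leq D(f;F^2)$ holds for any real test function with $F(0)=1$, even if $F$ depends on $f$. We take
\begin{equation}\label{Test}
F_f(x)=h(x)-\sum_jY_j(f)\,g_j(x),\qquad h(0)=1,\quad g_j(0)=0,
\end{equation}
where the $Y_j(f)$ are Dirichlet polynomials in the Hecke eigenvalues of $f$. The longer the polynomial $Y_j$, the smaller the exponential type allowed for $g_j$. For a suitable two-parameter collection of polynomials, the average of $D(f;F_f^2)$ is given by the quadratic form below.

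Let $Q=(0,\frac12)^2$. We call a pair $(h,g)$, with $g=(g_{u,v})_{(u,v)\in Q}$, \emph{admissible} if $h$ and the $g_{u,v}$ are even entire functions, real on $\R$, such that:
\begin{enumerate}[\hspace{1cm}(C1)]
\item $h\in L^2(\R)$, $\supp\wh h\subseteq[-1,1]$, and $h(0)=1$;
\item $g\in L^2(Q\times\R)$, $\supp\wh{g_{u,v}}\subseteq[-(1-u-v),1-u-v]$, and $g_{u,v}(0)=0$.
\end{enumerate}
Write $[\phi]_\eta(a,b):=\wh\phi(a)+\eta\,\wh\phi(b)$. With all of $u,u',v,v'$ ranging over $(0,\frac12)$, define
\begin{align}
\nonumber\Phi_\eta(h,g):={}&\int_\R\Big(h(x)^2+\iint g_{u,v}(x)^2\d u\d v\Big)W_\eta(x)\d x+4\iint[h\,g_{u,v}]_\eta(u+v,1+u-v)\d u\d v\\
\label{Phi}&+2\iiint[g_{u,v}\,g_{u',v}]_\eta(u-u',1+u+u')\d u\d u'\d v\\
\nonumber&-2\iiint[g_{u,v}\,g_{u,v'}]_\eta(v-v',1-v-v')\d u\d v\d v'.
\end{align}

\smallskip
\noindent\emph{Extremal Problem}: Find $\mathbb B_\eta:=\inf\Phi_\eta(h,g)$, where the infimum is over all admissible pairs.

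\begin{theorem}\label{Reduction}
Assume GRH. Then $\mathcal R_\eta\leq\mathbb B_\eta$ for both signs $\eta$.
\end{theorem}

\begin{theorem}\label{Numerics}
We have $\mathbb B_+<0.8496$ and $\mathbb B_-<1.109$.
\end{theorem}

\noindent{\sc Remark.} Restricting to $g=0$ recovers the problem solved in \cite{ILS}. We do not determine $\mathbb B_\eta$ exactly. In Section \ref{Conclusion} we show that $\mathbb B_+\geq2\log\frac32=0.8109\ldots$.

\subsection{Sums over products of primes}
For a function $X$ on $H(N)$ we use the harmonic average
\[
\langle X\rangle:=\frac{\Gamma(k-1)}{(4\pi)^{k-1}}\sum_{f\in H(N)}\frac{X(f)}{\|f\|^2},
\]
where $\|f\|$ is the Petersson norm. Given smooth, compactly supported functions $\psi_1,\ldots,\psi_n$ on $[0,\infty)$, put
\begin{equation}\label{DefY}
Y_f(\psi_1,\ldots,\psi_n):=\sum_{p_1,\ldots,p_n\neq N}\lambda_f(p_1\cdots p_n)\prod_{i=1}^n\psi_i\left(\frac{\log p_i}\L\right)\frac{\log p_i}{\L\sqrt{p_i}}.
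\end{equation}
The primes need not be distinct, and the expression equals $1$ when $n=0$.

\begin{theorem}\label{Moments}
Assume GRH. Suppose that $\supp\psi_i\subseteq[0,\sigma_i]$ with $\sigma_1+\cdots+\sigma_n<2$, and that at most one of these supports contains $0$. For each fixed integer $m\geq1$ we have
\begin{align}
\label{Untwisted}\lim_{N\to\infty}\big\langle\lambda_f(m)Y_f(\psi_1,\ldots,\psi_n)\big\rangle&=\one_{\{m=1,\,n=0\}},\\
\label{Twisted}\lim_{N\to\infty}\big\langle\eps_f\lambda_f(m)Y_f(\psi_1,\ldots,\psi_n)\big\rangle&=\frac{\one_{\{m=1\}}}2\sum_{e\in\{\pm1\}^n}\int_{(0,\infty)^n}\one_{\{e\cdot a>1\}}\prod_{i=1}^ne_i\psi_i(a_i)\d a.
\end{align}
\end{theorem}

We prove this in Section \ref{MomentsProof}. The treatment of Kloosterman sums follows \cite{ILS,HM,Coh}. The case of equal test functions is essentially contained in \cite{Coh}, but we need supports of very different sizes. The idea of weighting sums over zeros by Dirichlet polynomials also has precedents, notably in the work of Conrey, Ghosh, and Gonek \cite{CGG} on simple zeros of $\zeta(s)$ and of Radziwi\l\l\ and Soundararajan \cite{RS} on the distribution of central values.

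We shall use two standard formulas. The first is the explicit formula \cite[Section 4]{ILS}. Under GRH, for an even Schwartz function $\phi$ with $\wh\phi$ compactly supported,
\begin{equation}\label{Explicit}
D(f;\phi)=\wh\phi(0)+\frac{\phi(0)}2-2Y_f(\wh\phi)+O\left(\frac{\log\L}\L\right),
\end{equation}
uniformly in $f$. The second is the Petersson formula for newforms. If $N\nmid m$ and $N^2\nmid n$, then
\begin{equation}\label{Petersson}
\langle\lambda_f(m)\lambda_f(n)\rangle=\one_{\{m=n\}}+2\pi i^{-k}\sum_{N\mid c}\frac{S(m,n;c)}cJ_{k-1}\left(\frac{4\pi\sqrt{mn}}c\right)+O\left(\frac{d(m)d(n)}{N\cdot(n,N)}\right).
\end{equation}
This is \cite[Proposition 2.8]{ILS}, with the contribution of level one estimated by Deligne's bound. By the \emph{trivial estimate} for such a sum over $c$ we mean the one given by $|S(m,n;c)|\leq d(c)(m,n,c)^{1/2}c^{1/2}$ and $J_{k-1}(x)\ll x$. Implied constants may depend on $k$ and on all data that are fixed as $N\to\infty$.

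\section{Proof of Theorem \ref{Reduction}: Test Functions Depending on the Form}

In this section we take Theorem \ref{Moments} for granted.

\subsection{Products of prime sums}
Let $\mathcal A$ and $\mathcal A'$ be finite lists of functions in $C_c^\infty((0,\infty))$, and let the list $\mathcal A''$ be empty or consist of a single function $\wh\phi$ as in \eqref{Explicit}. A \emph{pairing} is a set of disjoint pairs of entries, possibly empty, such that the two members of each pair come from different lists.

\begin{lemma}\label{Wick}
For some $\delta>0$ we have, uniformly in $f$,
\[
Y_f(\mathcal A)Y_f(\mathcal A')Y_f(\mathcal A'')=\sum_{\text{\rm pairings }\pi}\Big(\prod_{\{\psi,\psi'\}\in\pi}(\psi,\psi')_N\Big)Y_f(\text{\rm unpaired entries})+O(N^{-\delta}),
\]
where the numbers $(\psi,\psi')_N$ do not depend on $f$ and tend to $\int_0^\infty a\,\psi(a)\psi'(a)\d a$.
\end{lemma}

\begin{proof}
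Take $(\psi,\psi')_N=\sum_{p\neq N}(\psi\psi')(\log p/\L)\log^2p/(p\L^2)$, which has the stated limit by the prime number theorem. Expand both sides as sums over tuples of primes. By multiplicativity and the relation $\lambda_f(p)^2=\lambda_f(p^2)+1$, the two sides agree on every tuple in which no prime occurs three or more times.

Sort the remaining tuples by their pattern of coincidences, and remove the conditions of distinctness by inclusion--exclusion. On each side we get a bounded number of products of sums over a single prime, with one sum for each block of a partition of the entries. At least one block has three or more elements. A block with one element contributes $Y_f(\psi)$, which is $O(\L)$ by \eqref{Explicit} and the bound $D(f;\phi)\ll\L$. A block with two elements contributes $O(1)$. A larger block only involves primes $p\geq N^{\delta_0}$, for a fixed $\delta_0>0$, and contributes $O(N^{-\delta_0/2})$.
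\end{proof}

A \emph{kernel} is a sequence $K=(K_n)_{n\geq0}$, where $K_n$ is a symmetric function on $(0,\infty)^n$. We call it \emph{elementary of length at most $\sigma$} if only finitely many $K_n$ are non-zero and each is a finite linear combination of products $\psi_1\otimes\cdots\otimes\psi_n$, with $\psi_i\in C_c^\infty((0,\infty))$ and $\sum_i\max\supp\psi_i\leq\sigma$. In that case we set $Y_f(K)=\sum_nY_f(K_n)/n!$, extending \eqref{DefY} by linearity.

To two kernels we attach the measure $\mu_{K,K'}$ on $\R$ given by
\begin{equation}\label{DefMu}
\int F\d\mu_{K,K'}=\sum_{j,n,n'\geq0}\frac1{j!\,n!\,n'!}\int K_{j+n}(c,a)K'_{j+n'}(c,a')\,c_1\cdots c_j\sum_{e\in\{\pm1\}^{n+n'}}\Big(\prod_ie_i\Big)F\big(e\cdot(a,a')\big),
\end{equation}
where the integral is over $(c,a,a')\in(0,\infty)^{j+n+n'}$. Only the terms with $n=n'=0$ contribute to its total mass. For $c>0$ define the kernel $\partial_cK$ by $(\partial_cK)_n(a)=cK_{n+1}(c,a)$. With $\mu=\mu_{K,K'}$ and $\nu_c=\mu_{\partial_cK,K'}+\mu_{K,\partial_cK'}$, put
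\begin{equation}\label{DefE}
\begin{split}
\E_\eta(K,K';\phi):={}&\Big(\wh\phi(0)+\frac{\phi(0)}2\Big)\Big(\mu(\R)+\frac\eta2\,\mu(1,\infty)\Big)\\
&-\int_0^\infty\wh\phi(c)\Big\{2\nu_c(\R)+\eta\,\nu_c(1,\infty)+\eta\,\mu(1-c,1+c]\Big\}\d c.
\end{split}
\end{equation}

\begin{lemma}\label{Limit}
Let $K,K'$ be elementary of lengths at most $\sigma,\sigma'<1$, and let $\phi$ be an even Schwartz function with $\wh\phi$ supported in $|\xi|<2-\sigma-\sigma'$. For any fixed finite sum $P_f=\sum_mc_m\lambda_f(m)$,
\[
\lim_{N\to\infty}\big\langle(1+\eta\eps_f)P_f\,Y_f(K)Y_f(K')D(f;\phi)\big\rangle=c_1\,\E_\eta(K,K';\phi).
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{Wick} and then Theorem \ref{Moments}. There are $\binom{j+n}j\binom{j+n'}jj!$ pairings with $j$ pairs between two lists of sizes $j+n$ and $j+n'$. Hence, with $X_f=P_fY_f(K)Y_f(K')$,
\[
\langle X_f\rangle\to c_1\mu(\R)\qquad\text{and}\qquad\langle\eps_fX_f\rangle\to\frac{c_1}2\mu(1,\infty).
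\]
When the factor $Y_f(\wh\phi)$ is present, it is either paired, which replaces $\mu$ by $\nu_c$, or unpaired. Thus
\[
\langle X_fY_f(\wh\phi)\rangle\to c_1\int_0^\infty\wh\phi(c)\nu_c(\R)\d c,\qquad\langle\eps_fX_fY_f(\wh\phi)\rangle\to\frac{c_1}2\int_0^\infty\wh\phi(c)\big\{\nu_c(1,\infty)+\mu(1-c,1+c]\big\}\d c.
\]
Now insert \eqref{Explicit}. Its error term is negligible by Cauchy--Schwarz, since the first limit above, with $P_f=1$, shows that $\langle|Y_f(K)|^2\rangle$ and $\langle|Y_f(K')|^2\rangle$ are bounded.
\end{proof}

\subsection{A two-parameter family of kernels}
For $\Omega\in C_c^\infty(\R^2)$ define
\[
K^\Omega_n(a):=\frac1{a_1\cdots a_n}\sum_{I\subseteq\{1,\ldots,n\}}(-1)^{|I|}\,\Omega\Big(\sum_{i\in I}a_i,\sum_{i\notin I}a_i\Big).
\]
The sum vanishes when some $a_i=0$, so each $K_n^\Omega$ is continuous and bounded. The corresponding Dirichlet coefficients are M\"obius divisor sums of the kind used in Selberg's sieve. The kernels are continuous analogues of the Schur functions of hook shape \cite[Chapter I]{Mac}, although we shall not use this fact. We write
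\[
\kappa=\Omega(0,0)\qquad\text{and}\qquad\omega(u,v)=\Big(\frac\partial{\partial v}-\frac\partial{\partial u}\Big)\Omega(u,v)\quad(u,v\geq0),
\]
and similarly $\kappa',\omega'$ for a second function $\Omega'$.

\begin{lemma}\label{Hooks}
For $K=K^\Omega$ and $K'=K^{\Omega'}$, the series \eqref{DefMu} converges absolutely in total variation. The same holds for the series defining $\nu_c$, with a bound that is uniform in $c$. Moreover, for $x>0$,
\begin{align}
\label{Mass}\mu(\R)&=\kappa\kappa'+\int_0^\infty\!\!\int_0^\infty\omega\,\omega'\d u\d v,\\
\label{Right}\mu(x,\infty)&=2\int_0^\infty(\kappa'\omega+\kappa\omega')(u,u+x)\d u+2\int_0^\infty\!\!\int_0^x\omega(u,v)\,\omega'(u,x-v)\d v\d u,\\
\label{Left}\mu(-\infty,-x)&=-2\int_0^\infty(\kappa'\omega+\kappa\omega')(v+x,v)\d v+2\int_0^\infty\!\!\int_0^x\omega(u,v)\,\omega'(x-u,v)\d u\d v.
\end{align}
\end{lemma}

\begin{proof}
By Fourier inversion, $\Omega$ is an integral of the functions $e^{-\alpha u-\beta v}$, with $\alpha,\beta\in1+i\R$, against a rapidly decreasing weight. For such an exponential we have $\kappa=1$, $\omega=(\alpha-\beta)e^{-\alpha u-\beta v}$, and
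\[
K_n=\psi^{\otimes n},\qquad\psi(a)=\frac{e^{-\beta a}-e^{-\alpha a}}a.
\]
Here $|a\psi(a)|\leq2$ and $\|\psi\|_1\ll\log(2+|\alpha-\beta|)$. For two exponentials, the total variations of the terms of \eqref{DefMu} add up to at most $\exp(4\|\psi\|_1+2\|\psi'\|_1)$, which grows polynomially in the parameters. Also $\partial_cK=c\psi(c)K$. This proves the assertions on convergence. Since both sides of \eqref{Mass}--\eqref{Left} are bilinear, it also reduces these identities to the case of exponentials, where we may assume $\alpha\neq\alpha'$ and $\beta\neq\beta'$.

For $|{\rm Re}\,\tau|<1$, summing \eqref{DefMu} and using Frullani's integral gives
\[
\int e^{\tau x}\d\mu(x)=\exp\left(\int_0^\infty\big\{a\psi\psi'+(\psi+\psi')(e^{\tau a}-e^{-\tau a})\big\}\d a\right)=C\,R_{\alpha,\beta}(\tau)R_{\alpha',\beta'}(\tau),
\]
where
\[
C=\frac{(\alpha+\beta')(\alpha'+\beta)}{(\alpha+\alpha')(\beta+\beta')}=1+\frac{(\alpha-\beta)(\alpha'-\beta')}{(\alpha+\alpha')(\beta+\beta')},\qquad R_{\alpha,\beta}(\tau)=\frac{(\alpha-\tau)(\beta+\tau)}{(\beta-\tau)(\alpha+\tau)}.
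\]
Setting $\tau=0$ gives \eqref{Mass}. The restriction of $\mu$ to $(0,\infty)$ is determined by the partial fractions at $\tau=\beta$ and $\tau=\beta'$, a term $A/(\beta-\tau)$ corresponding to the density $Ae^{-\beta x}$. Since
\[
C\,R_{\alpha',\beta'}(\beta)=\frac{(\alpha+\beta')(\alpha'-\beta)}{(\alpha+\alpha')(\beta'-\beta)}=1+\frac{(\alpha+\beta)(\alpha'-\beta')}{(\alpha+\alpha')(\beta'-\beta)},
\]
and symmetrically at $\beta'$, we find
\[
\mu(x,\infty)=2\,\frac{\alpha-\beta}{\alpha+\beta}\,e^{-\beta x}+2\,\frac{\alpha'-\beta'}{\alpha'+\beta'}\,e^{-\beta'x}+2\,\frac{(\alpha-\beta)(\alpha'-\beta')}{\alpha+\alpha'}\cdot\frac{e^{-\beta x}-e^{-\beta'x}}{\beta'-\beta}.
\]
This is \eqref{Right}. Finally, $R_{\alpha,\beta}(-\tau)=R_{\beta,\alpha}(\tau)$, so exchanging $(\alpha,\alpha')$ with $(\beta,\beta')$ gives \eqref{Left}.
\end{proof}

\begin{lemma}\label{Form}
If $\omega$ and $\omega'$ vanish outside $Q$, then
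\begin{align*}
\E_\eta(K^\Omega,K^{\Omega'};\phi)={}&\Big(\kappa\kappa'+\iint\omega\,\omega'\Big)\int_\R\phi\,W_\eta\d x-2\iint(\kappa'\omega+\kappa\omega')(u,v)\,[\phi]_\eta(u+v,1+u-v)\d u\d v\\
&+2\iiint\omega(u,v)\,\omega'(u',v)\,[\phi]_\eta(u-u',1+u+u')\d u\d u'\d v\\
&-2\iiint\omega(u,v)\,\omega'(u,v')\,[\phi]_\eta(v-v',1-v-v')\d u\d v\d v'.
\end{align*}
\end{lemma}

\begin{proof}
By definition, $\partial_cK^\Omega=K^{\Omega_c}$ with $\Omega_c(u,v)=\Omega(u,v+c)-\Omega(u+c,v)$. The data attached to $\Omega_c$ are
\[
\kappa_c=\int_0^c\omega(u,c-u)\d u\qquad\text{and}\qquad\omega_c(u,v)=\omega(u,v+c)-\omega(u+c,v).
\]
All of $\omega,\omega',\omega_c,\omega_c'$ vanish for $v\geq\frac12$. By \eqref{Right}, it follows that $\nu_c(1,\infty)=0$ and that $\mu(x,\infty)=0$ for $x\geq1$. From \eqref{Mass},
\begin{align*}
\int_0^\infty\wh\phi(c)\nu_c(\R)\d c={}&\iint(\kappa'\omega+\kappa\omega')\,\wh\phi(u+v)\\
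&+\iiint\omega(u,v)\omega'(u,v')\,\wh\phi(v-v')-\iiint\omega(u,v)\omega'(u',v)\,\wh\phi(u-u').
\end{align*}
Using \eqref{Right} for $c<1$ and \eqref{Left} for $c>1$,
\begin{align*}
\int_0^\infty\wh\phi(c)\mu(1-c,\infty)\d c={}&\mu(\R)\int_1^\infty\wh\phi(c)\d c+2\iint(\kappa'\omega+\kappa\omega')\,\wh\phi(1+u-v)\\
&+2\iiint\omega(u,v)\omega'(u,v')\,\wh\phi(1-v-v')-2\iiint\omega(u,v)\omega'(u',v)\,\wh\phi(1+u+u').
\end{align*}
Substitute these expressions into \eqref{DefE} and recall \eqref{Density}.
\end{proof}

\subsection{The harmonic average}
We next prove that, for any fixed finite sum $P_f=\sum_mc_m\lambda_f(m)$ which is non-negative on $H(N)$ for all large $N$,
\begin{equation}\label{Harmonic}
\limsup_{N\to\infty}\big\langle(1+\eta\eps_f)P_f\,r_f\big\rangle\leq c_1\mathbb B_\eta.
\end{equation}

Call an admissible pair \emph{simple} if $\wh h\in C_c^\infty((-1,1))$ and $g_{u,v}=\sum_j\omega_j(u,v)g_j$ is a finite sum of the following form. Each $\omega_j\in C_c^\infty(Q)$ is real and supported in $u+v<\sigma_j$ for some $\sigma_j<1$. Each $\wh{g_j}$ is real, even, smooth, of integral zero, and supported in $|\xi|<1-\sigma_j$.

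Simple pairs are dense among admissible pairs in $L^2(\R)\times L^2(Q\times\R)$. This is clear for $h$. If $g$ satisfies (C2) and is orthogonal to all products $\omega_j\otimes g_j$ as above, then for almost every $(u,v)$ the function $\wh{g_{u,v}}$ is constant on $|\xi|<1-u-v$, and so it is zero. Since $\|\wh{g_1g_2}\|_\infty\leq\|g_1\|_2\|g_2\|_2$, the form $\Phi_\eta$ is continuous. It therefore suffices to prove \eqref{Harmonic} with $\Phi_\eta(h,g)$ in place of $\mathbb B_\eta$, for a simple pair.

Let $\Omega_j(u,v)=\int_0^\infty\omega_j(u+t,v-t)\d t$, multiplied by a smooth cutoff equal to $1$ near $[0,1]^2$. Its data are $\kappa=0$ and $\omega=\omega_j$, and $K_n^{\Omega_j}$ is supported in $a_1+\cdots+a_n<\sigma_j$. The kernel $K^{(0)}=(1,0,0,\ldots)$ is also of the form $K^\Omega$, with $\kappa=1$ and $\omega=0$: take $\Omega$ to be a function of $u+v$ on the quadrant. Put $g_0=-h$ and $K^{(j)}=K^{\Omega_j}$ for $j\geq1$. Lemma \ref{Form} gives
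\begin{equation}\label{Identity}
\sum_{i,j\geq0}\E_\eta(K^{(i)},K^{(j)};g_ig_j)=\Phi_\eta(h,g).
\end{equation}

Let $\epsilon>0$. We replace each $K^{(j)}$ with $j\geq1$ by a real elementary kernel $\widetilde K^{(j)}$ of length at most $\sigma_j$, changing the left side of \eqref{Identity} by less than $\epsilon$. First discard the components with large $n$, as Lemma \ref{Hooks} permits. Then approximate each remaining component by a step function on a fine cubical grid, and replace the indicator of each cube by a product of smooth bumps supported inside it. These approximations are uniformly bounded, have a common compact support, and converge in $L^1$. Hence the finitely many integrals that remain in \eqref{DefE} converge as well.

Now define $F_f$ by \eqref{Test} with $Y_j(f)=Y_f(\widetilde K^{(j)})$. It is real on $\R$ and $F_f(0)=1$, so GRH gives $r_f\leq D(f;F_f^2)$. After expanding the square, every term satisfies the hypotheses of Lemma \ref{Limit}. Therefore
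\[
\limsup_{N\to\infty}\big\langle(1+\eta\eps_f)P_f\,r_f\big\rangle\leq\lim_{N\to\infty}\big\langle(1+\eta\eps_f)P_f\,D(f;F_f^2)\big\rangle\leq c_1\big(\Phi_\eta(h,g)+\epsilon\big),
\]
and \eqref{Harmonic} follows.

\subsection{Removing the weights}
As in \cite{KM,ILS}, we insert the value of the symmetric square $L$-function at $1$. Let $Z_f>0$ be the value at $s=1$ of
\[
\sum_{m=1}^\infty\frac{\lambda_f(m^2)}{m^s}=\frac{L(s,{\rm sym}^2f)}{(1-N^{-2s})\zeta(2s)}.
\]
By the Rankin--Selberg method, $Z_f/\|f\|^2$ is the same for all $f\in H(N)$. Thus
\begin{equation}\label{Natural}
\frac1{|H^\eta(N)|}\sum_{f\in H^\eta(N)}r_f=\frac{\langle(1+\eta\eps_f)Z_f\,r_f\rangle}{\langle(1+\eta\eps_f)Z_f\rangle}.
\end{equation}
Put $Z_{f,M}=\sum_{m\leq M}\lambda_f(m^2)/m$. Perron's formula and the Lindel\"of bound implied by GRH give $Z_f=Z_{f,N^{1/10}}+O(N^{-1/100})$. By \eqref{Petersson} and the trivial estimate,
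\[
\limsup_{N\to\infty}\big\langle(Z_f-Z_{f,M})^2\big\rangle\leq\sum_{m>M}\frac1{m^2}\leq\frac1M.
\]
Together with the case $n=0$ of Theorem \ref{Moments}, this shows that $\langle Z_f\rangle$ and the denominator in \eqref{Natural} tend to $1$.

Fix $M$. By the Weierstrass approximation theorem, there is a polynomial $P_f$ in the variables $\lambda_f(p)\in[-2,2]$, $p\leq M$, such that
\[
\max(Z_{f,M},0)\leq P_f\leq\max(Z_{f,M},0)+M^{-1/2}.
\]
The Hecke relations express it as a fixed finite sum $\sum c_m\lambda_f(m)$ for $N>M$. Since $Z_f>0$, we have $\limsup\langle(Z_f-P_f)^2\rangle\leq4/M$, and in particular $c_1=1+O(M^{-1/2})$.

We also have $\langle r_f^2\rangle\ll1$. Indeed, take $\phi\geq0$ with $\phi(0)=1$ and $\supp\wh\phi\subset(-\frac12,\frac12)$. Then $r_f\leq D(f;\phi)$, and $\langle Y_f(\wh\phi)^2\rangle\ll1$ by \eqref{Petersson} and the trivial estimate. By Cauchy--Schwarz, replacing $Z_f$ by $P_f$ changes the numerator in \eqref{Natural} by $O(M^{-1/2})$ for large $N$. Hence \eqref{Harmonic} gives $\mathcal R_\eta\leq\mathbb B_\eta+O(M^{-1/2})$, and we let $M\to\infty$. \qed

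\section{Proof of Theorem \ref{Numerics}: an Explicit Admissible Pair}

For $(u,v)\in Q$ write $s=|u-v|$ and $w=1-u-v$, so that $s<\min(w,1-w)$. With real parameters $b$ and $\theta$, define
\[
\wh h(\xi)=\Big(\tfrac12+b\big(|\xi|-\tfrac12\big)\Big)\one_{\{|\xi|<1\}},\qquad\wh{G_{u,v}}(\xi)=\sgn(v-u)\Big(\one_{\{|\xi|<s\}}-\frac sw\one_{\{|\xi|<w\}}\Big),
\]
and take $g=-\eta\theta G$. This pair is admissible. Let $\rho=(1+b)/2$ be the jump of $\wh h$ at $\pm1$.

\subsection{The main terms}
From \eqref{Density},
\[
\int_\R h^2W_\eta\d x=1+\frac{b^2}6-\eta\Big(\frac18+\frac b{12}\Big).
\]
On functions of $s$ and $w$, integration over $Q$ becomes integration with respect to $\d s\d w$ over $0<s<\min(w,1-w)$. We find $\iint\|G_{u,v}\|_2^2\d u\d v=2I$, where
\[
I:=\iint s\Big(1-\frac sw\Big)\d u\d v=\frac14-\frac{\log2}3=0.0189509\ldots.
\]
Since $G_{v,u}=-G_{u,v}$, the term of \eqref{Phi} with frequency $u+v$ vanishes, and the terms with frequencies $u-u'$ and $v-v'$ cancel each other.

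For the remaining cross term, note that $H(x):=\wh h(1-x)$ equals $(\rho-bx)\one_{\{x>0\}}$ for $x\leq1$. If $v>u$, then $\wh{G_{u,v}}$ is even with integral zero, and $s+w<1$, so
\begin{align*}
\wh{hG_{u,v}}(1-s)+\wh{hG_{v,u}}(1+s)&=\int_\R\wh{G_{u,v}}(\xi)\big\{H(s+\xi)-H(-s-\xi)\big\}\d\xi\\
&=\int_\R\wh{G_{u,v}}(\xi)\big\{\rho\,\sgn(s+\xi)-b(s+\xi)\big\}\d\xi=2\rho s\Big(1-\frac sw\Big).
\end{align*}
Hence $\iint\wh{hG_{u,v}}(1+u-v)\d u\d v=\rho I$, and we arrive at
\begin{equation}\label{Value}
\Phi_\eta(h,g)=1+\frac{b^2}6-\eta\Big(\frac18+\frac b{12}\Big)-4\theta\rho I+2\theta^2(I+\eta S),\qquad S:=-\frac{S_1}2+S_2-S_3,
\end{equation}
where
\[
S_1=\iint\!\!\int_1^\infty\wh{G_{u,v}^2}(\xi)\d\xi,\qquad S_2=\iiint\wh{G_{u,v}G_{u',v}}(1+u+u'),\qquad S_3=\iiint\wh{G_{u,v}G_{u,v'}}(1-v-v').
\]

\subsection{The correction term}
We show that $S$ is small compared with $I$.

\begin{lemma}\label{Small}
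We have $0<S<0.00078$.
\end{lemma}

\begin{proof}
If $\xi,\xi'<w$ and $\xi+\xi'>1$, then both exceed $1-w>s$. Therefore
\[
S_1=\int_{1/2}^1\int_0^{1-w}\frac{s^2}{w^2}\cdot\frac{(2w-1)^2}2\d s\d w=\frac16\Big(\frac{233}{48}-7\log2\Big)=0.000356\ldots.
\]
In the same way, only the ranges $\xi>s$ contribute to the convolution in $S_2$. Its integrand is
\[
\frac{(v-u)(v-u')}{(1-u-v)(1-u'-v)}\big(1-2(u+u'+v)\big)_+.
\]
Both factors in the denominator are at least $\frac12$ on the support. Using $2|xy|\leq x^2+y^2$ and the symmetry between $u$ and $u'$,
\[
|S_2|\leq4\iiint(v-u)^2\big(1-2(u+u'+v)\big)_+\d u\d u'\d v=\frac1{2880}=0.000347\ldots.
\]

Next, $S_3=\int_0^{1/2}(U_u*U_u)(1)\d u$, where $U_u(x)=\int_0^{1/2}\wh{G_{u,v}}(x-v)\d v$. This function vanishes for $x>1-u$, so only the range $u<x<1-u$ matters. In that range $|x-v|<w$ for all $v$, while $|x-v|<s$ exactly when $v>(x+u)/2$. Put $\ell=1-2u$ and $\Lambda=\log(1+1/\ell)$. Then
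\[
U_u(x)=\frac{1-u-x}2-q,\qquad q:=\int_0^{1/2}\frac{v-u}{1-u-v}\d v=\ell\Lambda-\frac12.
\]
It follows that $(U_u*U_u)(1)=\ell^3/24-q\ell^2/2+q^2\ell$, and so
\[
S_3=\frac12\int_0^1\Big\{\ell^3\Lambda^2-\Big(\ell^2+\frac{\ell^3}2\Big)\Lambda+\frac\ell4+\frac{\ell^2}4+\frac{\ell^3}{24}\Big\}\d\ell.
\]
For $j=0,1,2,3$, the integral $\int_0^1\ell^j\Lambda\d\ell$ equals $2\log2$, $\frac12$, $\frac23\log2-\frac16$, and $\frac5{24}$, respectively. Also $\int_0^1\Lambda/(1+\ell)\d\ell=\frac12\log^22+\frac{\pi^2}{12}$. Integrating by parts,
\[
\int_0^1\ell^3\Lambda^2\d\ell=\frac{\log^22}4+\frac12\int_0^1\frac{\ell^3\Lambda}{1+\ell}\d\ell=\frac43\log2-\frac13-\frac{\pi^2}{24}.
\]
Thus
\[
S_3=\frac{\log2}3-\frac{\pi^2}{48}-\frac5{192}=-0.000609\ldots.
\]
We conclude that $0.000431<-S_1/2-S_3<0.000432$, and the lemma follows from the bound for $S_2$.
\end{proof}

For $\eta=+1$ take $b=\frac13$ and $\theta=\rho I/(I+S)$, where $\rho=\frac23$. Then \eqref{Value} and Lemma \ref{Small} give
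\[
\mathbb B_+\leq\frac{187}{216}-\frac89\cdot\frac{I^2}{I+S}<\frac{187}{216}-\frac89\cdot0.0182<0.8496.
\]
For $\eta=-1$ take $b=-\frac15$ and $\theta=\rho=\frac25$. Since $S>0$,
\[
\mathbb B_-\leq1.115-\frac8{25}\,I<1.109.
\]
This proves Theorem \ref{Numerics}. \qed

\subsection{Proof of Theorem \ref{Main}}
The bounds for $\mathcal R_\pm$ follow from Theorems \ref{Reduction} and \ref{Numerics}. An even form with $L(\frac12,f)=0$ has $r_f\geq2$, so the proportion of such forms is at most $\mathcal R_+/2+o(1)$, and $\mathcal R_+/2<0.425$. An odd form has $r_f\geq1$, with $r_f\geq3$ if $L'(\frac12,f)=0$. The proportion of the latter is at most $(\mathcal R_--1)/2+o(1)$, and $(\mathcal R_--1)/2<0.0545$. Finally, (iii) is the case $k=2$ of the inequality $(\mathcal R_++\mathcal R_-)/2<0.98$. \qed

\section{Proof of Theorem \ref{Moments}: Averages of Prime Sums}\label{MomentsProof}

Recall that $\eps_f=-i^k\sqrt N\lambda_f(N)$ and $\lambda_f(N)\lambda_f(\ell)=\lambda_f(N\ell)$. For $N\nmid m\ell$, the sum $S(m,N\ell;Nc)$ equals $-S(m\overline N,\ell;c)$ if $N\nmid c$ and vanishes otherwise. Hence \eqref{Petersson} gives
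\begin{equation}\label{PeterssonTwisted}
\langle\eps_f\lambda_f(m)\lambda_f(\ell)\rangle=\frac{2\pi}{\sqrt N}\sum_{N\nmid c}\frac{S(m\overline N,\ell;c)}cJ_{k-1}\left(\frac{4\pi\sqrt{m\ell}}{c\sqrt N}\right)+O\left(\frac{d(\ell)}{N^{3/2}}\right).
\end{equation}

\subsection{Reductions}
The trivial estimate settles the case $n=0$, and the case $n=1$ with $\supp\psi_1\subseteq[0,\frac12]$. Splitting $\psi_1$ if $n=1$, and relabeling if $n\geq2$, we may suppose that $\supp\psi_1\subseteq[\delta,\infty)$ for some $0<\delta\leq1$.

We may also restrict \eqref{DefY} to primes $p_i\nmid2m$. Indeed, for large $N$ a prime $p\mid2m$ can only occur in the variable whose support contains $0$. Its contribution is $O(1/\L)$ times an average with $n-1$ functions and with $\lambda_f(m)\lambda_f(p)$ in place of $\lambda_f(m)$. That average is bounded, by induction on $n$.

Write the restricted sum as $\sum_\ell b(\ell)\lambda_f(\ell)\ell^{-1/2}$. Then $b(\ell)\ll1$, and $b$ is supported on $N^\delta\leq\ell\leq X:=N^{\sigma_1+\cdots+\sigma_n}$. Below, $\epsilon>0$ is small and fixed. There is no diagonal term in \eqref{Petersson}. The error terms in \eqref{Petersson} and \eqref{PeterssonTwisted} contribute $O(X^{1/2+\epsilon}/N)=o(1)$, and the moduli $c>N^5$ contribute $o(1)$ by the trivial estimate. We separate the variables with the formula
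\begin{equation}\label{Mellin}
J_{k-1}(x)=\frac1{2\pi i}\int_{(\sigma)}\J(s)x^{-s}\d s,\qquad\J(s)=2^{s-1}\frac{\Gamma\big(\frac{k-1+s}2\big)}{\Gamma\big(\frac{k+1-s}2\big)},\qquad-1<\sigma<0.
\end{equation}
The function $\J$ is holomorphic in ${\rm Re}\,s>-1$, satisfies $\J(\sigma+it)\ll(1+|t|)^{\sigma-1}$ in closed substrips, and has $\J(1)=1$.

\subsection{Non-principal characters}
For a character $\chi$ modulo $c$, let $G_\chi(a)=\sum_{x\bmod c}\chi(x)e^{2\pi iax/c}$. By orthogonality,
\begin{equation}\label{Characters}
S(a,\ell;c)=\frac1{\varphi(c)}\sum_{\chi\bmod c}G_\chi(a)G_\chi(\ell).
\end{equation}
We have $|G_\chi(a)|\leq\sqrt{c\cdot(a,c)}$, as follows from \cite[Theorem 9.12]{MV}, and $G_\chi(\ell_1\ell_2)=\overline\chi(\ell_2)G_\chi(\ell_1)$ if $(\ell_2,c)=1$. Under GRH,
\begin{equation}\label{PNT}
\sum_{p\leq y}\chi(p)p^{it}\log p=\one_{\{\chi=\chi_0\}}\frac{y^{1+it}}{1+it}+O\Big(y^{1/2}\log^2\big(cy(2+|t|)\big)\Big).
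\end{equation}

Let $\chi\neq\chi_0$, $c\leq N^5$, and $s=-1+\epsilon+it$. In the sum $\sum_\ell b(\ell)G_\chi(\ell)\ell^{-(1+s)/2}$, fix the set $I$ of indices $i$ with $p_i\mid c$. There are $O(\L^n)$ choices for these primes, and their product $\ell_1$ satisfies
\[
\big|G_\chi(\ell_1)\ell_1^{-(1+s)/2}\big|\leq\sqrt c\,\prod_{i\in I}N^{\sigma_i/2}.
\]
The sums over the other primes separate. By \eqref{PNT} and partial summation, the one over $p_i$ is $\ll N^{\sigma_i/2}\log^2(N(2+|t|))$. The whole sum is therefore $\ll\sqrt{cX}\,(N(2+|t|))^\epsilon$.

Since $G_\chi(m)$ and $G_\chi(m\overline N)$ are $O(\sqrt c)$, we may use \eqref{Mellin} with $\sigma=-1+\epsilon$ to bound the contributions of the non-principal characters to \eqref{Untwisted} and \eqref{Twisted} by
\[
N^\epsilon\sqrt X\sum_{\substack{c\leq N^5\\N\mid c}}c^{-1+\epsilon}\qquad\text{and}\qquad N^{\epsilon-1/2}\sqrt X\sum_{c\leq N^5}\big(c\sqrt N\big)^{-1+\epsilon},
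\]
respectively. Both are $\ll\sqrt XN^{-1+7\epsilon}=o(1)$.

\subsection{The principal character}
The remaining term of \eqref{Characters} is $R_c(m)R_c(\ell)/\varphi(c)$, where the Ramanujan sum satisfies $|R_c(\ell)|\leq(c,\ell)$. Its contribution to \eqref{Untwisted} is
\[
\ll\sum_{N\mid c}\frac1{c^2\varphi(c)}\sum_{\ell\leq X}(c,\ell)\ll XN^{-3}=o(1),
\]
which proves \eqref{Untwisted}.

In \eqref{Twisted} we restore the moduli $c>N^5$, at a cost of $o(1)$, and apply \eqref{Mellin} with $s=1-z$. The contribution becomes
\[
\mathcal M=\frac1{2\pi i}\int_{(1+\epsilon)}\frac{2\pi\J(1-z)}{(4\pi\sqrt m)^{1-z}}\,N^{-z/2}\sum_\ell\frac{b(\ell)}{\ell^{1-z/2}}\sum_{N\nmid c}\frac{R_c(m)R_c(\ell)}{\varphi(c)c^z}\d z.
\]
As $(m,\ell)=1$, only squarefree $c$ contribute. For ${\rm Re}\,z>0$ the sum over $c$ equals $Z(z)\prod_{p\mid\ell}\vartheta_p(z)$, where
\[
Z(z)=\prod_{p\mid m}(1-p^{-z})\prod_{p\nmid mN}\Big(1+\frac{p^{-z}}{p-1}\Big)\qquad\text{and}\qquad\vartheta_p(z)=\frac{1-p^{-z}}{1+p^{-z}/(p-1)}.
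\]
The function $Z(z)/\zeta(1+z)$ is holomorphic and bounded in ${\rm Re}\,z\geq-\frac14$, uniformly in $N$, and its value at $0$ is $\one_{\{m=1\}}(1-1/N)$. Also $|\vartheta_p(z)|\leq4$ for odd $p$ and ${\rm Re}\,z>0$.

Inclusion--exclusion on the coincidences among $p_1,\ldots,p_n$ gives
\begin{equation}\label{Factor}
\sum_\ell\frac{b(\ell)}{\ell^{1-z/2}}\prod_{p\mid\ell}\vartheta_p(z)=\prod_{i=1}^nB_i(z)+E(z),\qquad B_i(z)=\sum_{p\nmid2mN}\psi_i\left(\frac{\log p}\L\right)\frac{\vartheta_p(z)\log p}{\L\,p^{1-z/2}}.
\end{equation}
Here $E(z)$ is a fixed linear combination of products over the blocks of a partition of $\{1,\ldots,n\}$, in which some block has at least two elements. Write $z=x+it$, with $1/\L\leq x\leq1+\epsilon$. A block $\{i\}$ contributes $B_i(z)$, and a larger block contributes
\begin{equation}\label{Block}
\ll\sum_{N^\delta\leq p\leq N^2}p^{x-2}\ll\L\,N^{2\epsilon}\min\big(1,N^{\delta(x-1)}\big).
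\end{equation}
Since $\vartheta_p(z)p^{z/2}=p^{z/2}-p^{-z/2}+O(1/p)$, partial summation in \eqref{PNT} gives
\begin{equation}\label{Bi}
B_i(z)=M_i\Big(\frac{z\L}2\Big)+O\Big(\log^2\big(N(2+|t|)\big)\max_{a\in\supp\psi_i}N^{a(x-1)/2}\Big),
\end{equation}
where $M_i(\tau):=\int_0^\infty\psi_i(a)(e^{\tau a}-e^{-\tau a})\d a$.

Move the part of the contour with $|t|\leq N^\epsilon$ to the line $x=1/\L$. The rest of the contour then consists of two horizontal segments and two vertical rays, on which $|t|\geq N^\epsilon$. There, repeated integration by parts shows that the main term in \eqref{Bi} is absorbed by the error term. Consequently each factor of each product in \eqref{Factor} is $\ll N^{2\epsilon}\log^2(N|t|)$, and the factor containing the index $1$ is smaller by $\min(1,N^{\delta(x-1)/2})$. We have $Z(z)\ll\L$, $\J(1-z)\ll|t|^{-x}$, and
\[
N^{-x/2}\min\big(1,N^{\delta(x-1)/2}\big)\leq N^{-\delta/2}.
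\]
So this part of the contour contributes $\ll N^{-\delta/2+O(\epsilon)}=o(1)$.

On the segment $x=1/\L$, $|t|\leq N^\epsilon$, every $B_i(z)$ is $O(1)$ by Mertens' estimate. By \eqref{Block} and \eqref{Bi}, we may discard $E(z)$ and replace $B_1(z)$ by $M_1(z\L/2)$, again at a cost of $N^{-\delta/2+O(\epsilon)}$. Now substitute $z=2\tau/\L$. The function $M_1$ decays rapidly on the line ${\rm Re}\,\tau=\frac12$, and the other factors are bounded there, including $(2/\L)Z(2\tau/\L)$. For fixed $\tau$,
\[
\frac2\L Z\Big(\frac{2\tau}\L\Big)\to\frac{\one_{\{m=1\}}}\tau\qquad\text{and}\qquad B_i\Big(\frac{2\tau}\L\Big)\to M_i(\tau),
\]
the latter by the prime number theorem. Dominated convergence yields
\[
\lim_{N\to\infty}\mathcal M=\frac{\one_{\{m=1\}}}2\cdot\frac1{2\pi i}\int_{(1/2)}e^{-\tau}\prod_{i=1}^nM_i(\tau)\,\frac{\d\tau}\tau.
\]
By Perron's formula this is the right side of \eqref{Twisted}. \qed

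\section{Concluding Remarks}\label{Conclusion}

The pair used for Theorem \ref{Numerics} was chosen so that the integrals can be evaluated by hand, and we do not claim that it is extremal. The following bound limits what further optimization could give for even forms.

\begin{proposition}
We have $\mathbb B_+\geq2\log\frac32$.
\end{proposition}

\begin{proof}
Let $c_a(x)=2\cos2\pi ax$. Then $\int_\R\phi\,c_ac_b\d x=2[\phi]_+(a-b,a+b)$ for even integrable $\phi$, and $\int_0^{1/2}c_{1/2-v}^2\d v=W_+$. Given an admissible pair, set
\[
T_v=h\,c_{1/2-v}+\int_0^{1/2}g_{u,v}\,c_{1/2+u}\d u.
\]
Expanding the squares shows that
\[
\Phi_+(h,g)=\int_0^{1/2}\|T_v\|_2^2\d v+\int_0^{1/2}\!\!\int_\R\bigg\{W_+\int_0^{1/2}g_{u,v}^2\d v-\Big(\int_0^{1/2}g_{u,v}\,c_{1/2-v}\d v\Big)^2\bigg\}\d x\d u.
\]
The expression in braces is non-negative by Cauchy--Schwarz. Moreover, $T_v(0)=2$ and $\wh{T_v}$ is supported in an interval of length $3-2v$, so $\|T_v\|_2^2\geq4/(3-2v)$. Integrating in $v$ completes the proof.
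\end{proof}

Thus the best proportion of non-vanishing for even forms that Theorem \ref{Reduction} can yield lies between $57.5\%$ and $1-\log\frac32=59.45\ldots\%$. The conjectured $100\%$ is beyond this method.

\end{document}
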